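\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathscr{D}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Sp}{\mathscr{S}}
\newcommand{\Pm}{\mathscr{P}}

\title{Brownian Images and Sets of Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be Brownian motion in $\R^d$, and $F$ a non-random compact set of times. We give two exact criteria in the harmonic analysis of $B(F)$:\\
\indent (1) $B(F)$ is a.s.\ a set of multiplicity if $F$ carries a probability measure for which the largest mass of $k$ intervals of length $2^{-k}$ tends to zero. Otherwise $B(F)$ is a.s.\ a set of uniqueness. This closes the gap between the classical conditions of Kahane and Salem.\\
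\indent (2) For $2<q<\infty$, $B(F)$ supports a nonzero distribution with Fourier transform in $L^q$ if and only if $F$ carries a measure of finite energy, for an explicit nonlinear energy. This holds for the Brownian sheet as well.\\
\indent The main step toward (1) is a new deterministic criterion for uniqueness. It turns approximate interpolation on dissociate sets into exact cancellation at a bounded cost.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B=\{B(t)\}_{t\ge0}$ be Brownian motion in $\R^d$, and let $F$ be a nonempty, non-random, compact set of times. A compact set $E\subset\R^d$ is a \emph{set of multiplicity} if it supports a nonzero distribution $S$ such that
\begin{equation}\label{eq:pf}
 \hat S(\xi)=\langle S,e^{-i\xi\cdot x}\rangle\longrightarrow0\qquad(|\xi|\to\infty).
\end{equation}
Otherwise it is a \emph{set of uniqueness}. When $d=1$ this is the notion of Riemann and Cantor: a trigonometric series that converges to zero off $E$ (mod $2\pi$) must have zero coefficients. See Kahane and Salem (1994). A finite measure that satisfies \eqref{eq:pf} is a \emph{Rajchman measure}. We ask for which sets $F$ the image $B(F)$ is a set of uniqueness.

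Two partial answers are classical. Kahane (1966; 1985, Chapter 17) proved that if a measure $\theta$ on $F$ satisfies $\theta(I)\le h(|I|)$ for all intervals $I$, with $h$ concave, then its image $\mu=\theta\circ B^{-1}$ a.s.\ satisfies
\[
 |\hat\mu(\xi)|^2=O\left(h(|\xi|^{-2})\log|\xi|\right).
\]
Hence $B(F)$ is a set of multiplicity when $F$ has positive Hausdorff measure in a gauge $h(r)=o(1/\log(1/r))$. In the other direction, a theorem of Salem says that a compact set is a set of uniqueness if, along a sequence $r\to0$, it can be covered by $o(\log(1/r))$ intervals of length $r$ (Kahane and Salem, 1994). This covering property passes from $F$ to $B(F)$.

Neither condition is necessary; see Section~\ref{sec:final}. To our knowledge, no exact condition has been found before. In order to state one, let $\D_k$ be the family of closed dyadic intervals of length $2^{-k}$. Let $\Pm(F)$ be the set of probability measures on $F$. We call $\theta\in\Pm(F)$ \emph{log-diffuse} if
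\begin{equation}\label{eq:Q}
 Q_k(\theta)=\max_{I_1,\ldots,I_k\in\D_k}\theta(I_1\cup\cdots\cup I_k)\longrightarrow0\qquad(k\to\infty).
\end{equation}

\begin{theorem}\label{th:U}
Let $d\ge1$, and let $F\subset\R_+$ be compact. If $F$ carries a log-diffuse measure, then a.s.\ $B(F)$ is a set of multiplicity, and it carries a Rajchman probability measure. Otherwise $B(F)$ is a.s.\ a set of uniqueness.
\end{theorem}

The second assertion is the difficult one. It is not enough to rule out Rajchman measures. Piatetski-Shapiro (1954) found a set of multiplicity that carries none, and K\"orner (1973) found one that is even a Helson set. Theorem~\ref{th:U} shows in particular that this phenomenon a.s.\ does not occur for $B(F)$.

The statement about measures is simpler, and extends to several parameters. The $(N,d)$-Brownian sheet is $B(t)=W([0,t])$ for $t\in\R_+^N$, where $W$ is $\R^d$-valued white noise. In this setting $\D_k$ denotes the closed dyadic cubes of side $2^{-k}$.

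\begin{theorem}\label{th:R}
Let $B$ be the $(N,d)$-Brownian sheet, and $F\subset(0,\infty)^N$ compact. If $\theta\in\Pm(F)$ is log-diffuse, then $\theta\circ B^{-1}$ is a.s.\ Rajchman. If $F$ carries no log-diffuse measure, then a.s.\ $B(F)$ carries no nonzero Rajchman measure.
\end{theorem}

One can also replace \eqref{eq:pf} by the requirement $\hat S\in L^q$, which arises in Wiener's problem on the closure of translates. Beurling (1951) showed that a linear set of dimension less than $2/q$ supports no such $S\neq0$, and Salem (1951) showed that this exponent is sharp. For Brownian images the critical exponent can be read from Kahane's estimate. See Khoshnevisan, Wu, and Xiao (2006) for the sheet, and Fraser (2022) for related $L^q$ exponents. Deterministic endpoint results are due to Dobronravov (2026). We obtain an exact condition in terms of the energy
\begin{equation}\label{eq:J}
 J_q(\theta)=\int_0^\infty\left(\iint e^{-\kappa|s-t|}\,\theta(ds)\,\theta(dt)\right)^{q/2}\kappa^{(d/2)-1}\,d\kappa .
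\end{equation}

\begin{theorem}\label{th:Lq}
Let $B$ be the $(N,d)$-Brownian sheet, $F\subset(0,\infty)^N$ compact, and $2<q<\infty$. If $\theta\in\Pm(F)$ and $J_q(\theta)<\infty$, then the Fourier transform of $\theta\circ B^{-1}$ is a.s.\ in $L^q$. If $J_q\equiv\infty$ on $\Pm(F)$, then a.s.\ $B(F)$ supports no nonzero distribution $S$ with $\hat S\in L^q$.
\end{theorem}

Note that $J_2$ is a multiple of the Riesz energy of order $d/2$. The corresponding result for $q=2$ is the capacity criterion for $B(F)$ to have positive Lebesgue measure. That criterion is due to Hawkes (1977) when $N=1$, and to Khoshnevisan and Xiao (2007) for general $N$.

Let $1<p<2$, $q=p/(p-1)$, and $f\in L^1\cap L^p$. It is classical that the translates of $f$ span $L^p$ if the zero set of $\hat f$ supports no nonzero distribution with transform in $L^q$. They fail to span if that set supports a nonzero measure with transform in $L^q$ (Beurling, 1951). In general the zero set does not decide the matter (Lev and Olevskii, 2011). By Theorem~\ref{th:Lq}, a Brownian image does.

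\begin{corollary}
Under the assumptions of Theorem~\ref{th:Lq}, the following holds a.s.\ for every $f\in L^1\cap L^p$ with $\{\hat f=0\}=B(F)$: the translates of $f$ span $L^p(\R^d)$ if and only if $J_q\equiv\infty$ on $\Pm(F)$.
\end{corollary}

Here is the plan. Section 2 fixes notation, and Section 3 proves Theorem~\ref{th:R}. Sections 4 and 5 are deterministic, and contain our criterion for uniqueness. Theorems~\ref{th:U} and~\ref{th:Lq} are proved in Sections 6 and 7. Section 8 gives two examples.

The letter $A$ stands for a finite positive constant whose value may change. For Brownian motion, $B(F+1)-B(1)$ has the law of $B(F)$. So we may always assume that $F\subset(0,\infty)^N$.

\section{Trees and Splines}

\subsection{The Dyadic Tree}
Let $\T$ be the set of sequences $I_0\supset I_1\supset\cdots$ in which each $I_k\in\D_k$ meets $F$. This is a compact metrizable space. For $I\in\D_k$, the \emph{cylinder} $[I]=\{I_k=I\}$ is open and closed, and is said to have level $k$. The map $\pi$ that sends a sequence to its point of intersection is continuous, and maps $\T$ onto $F$.

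\subsection{Splines}
Let $\Gamma_m=2^{-m}\Z^d$, and define
\[
 \varphi(x)=\prod_{l=1}^d(1-|x_l|)_+,\qquad \varphi_{m,z}(x)=\varphi(2^m(x-z))\quad(z\in\Gamma_m).
\]
For each $m$ the functions $\varphi_{m,z}$ sum to one. Let $\Sp_m$ consist of the functions $f=\sum_{z\in\Gamma_m}f(z)\varphi_{m,z}$ whose node values $f(z)$ equal a constant $c$ outside a finite set. These spaces increase with $m$. In particular,
\begin{equation}\label{eq:refine}
 \varphi_{m,z}(x)=\sum_{z'\in\Gamma_{m'}}\varphi_{m,z}(z')\,\varphi_{m',z'}(x)\qquad(m\le m').
\end{equation}
Write $f=c+f_0$, and put $\|f\|=|c|+(2\pi)^{-d}\int|\hat f_0|$. This does not depend on $m$, and it dominates $\sup|f|$. We have $\hat\varphi\ge0$ and $\sum_{n\in\Z^d}\hat\varphi(\xi+2\pi n)=1$. Therefore $\|f_0\|$ is the mean value of the periodic function $|\sum_z f_0(z)e^{iz\cdot\xi}|$. Let $f\odot g$ be the element of $\Sp_m$ with node values $f(z)g(z)$. It follows that
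\begin{equation}\label{eq:alg}
 \|f\odot g\|\le\|f\|\,\|g\|\qquad(f,g\in\Sp_m).
\end{equation}

Finally, let $S$ be a compactly supported distribution with $\hat S\in L^q$ for some $2\le q\le\infty$. By mollifying $f$ and using Parseval's formula, we see that
\begin{equation}\label{eq:pair}
 f=0\text{ near }\operatorname{supp}S\quad\Longrightarrow\quad
 c\,\hat S(0)=-(2\pi)^{-d}\int\hat S(\xi)\hat f_0(-\xi)\,d\xi .
\end{equation}

\section{Proof of Theorem \ref{th:R}}

\subsection{First Part}
Let $\theta$ be log-diffuse, and write $\mu=\theta\circ B^{-1}$ and $Q_k=Q_k(\theta)$. Suppose $2^n\le|\xi|\le2^{n+1}$ with $n$ large, and set $k=\lfloor n/N\rfloor$. Partition $F$ by half-open dyadic cubes of side $2^{-k}$, and discard the $k$ heaviest. This removes mass at most $Q_k$. Each remaining cube $I$ has $\theta(I)\le Q_k/k$. Split these cubes into $3^N$ classes, so that within a class the tripled cubes $3I$ do not overlap.

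Fix a class. Let $h_I$ be the product of the $L^2$-normalized Haar functions of the $N$ sides of $3I$. Put $Z_I=\int h_I\,dW$ and $H_I(t)=\int_{[0,t]}h_I$. The $Z_I$ are independent standard Gaussian vectors, and they are independent of
\[
 B'=B-\sum_IZ_IH_I .
\]
Moreover, $H_I$ vanishes off $3I$, and $|H_I|^2\ge(2^{-k}/3)^N$ on $I$. Given $B'$, the variables $X_I=\int_Ie^{-i\xi\cdot B(t)}\,\theta(dt)$ are therefore independent. They satisfy
\[
 |X_I|\le\theta(I),\qquad|\E[X_I\mid B']|\le\theta(I)\exp\left(-3^{-N}2^{n-1}\right).
\]
Also $\sum_I\theta(I)^2\le Q_k/k$. Apply Hoeffding's inequality to the real and imaginary parts in each class. For each $\e>0$ and all large $n$, this gives
\[
 \P\left\{|\hat\mu(\xi)|>(3^N+1)\e\right\}\le4\cdot3^N\exp\left(-\frac{\e^2k}{4Q_k}\right).
\]
Since $Q_k\to0$, the right side decays faster than any exponential in $n$. The annulus $2^n\le|\xi|\le2^{n+1}$ has a $(1/n)$-net of at most $A(n2^n)^d$ points, and $\hat\mu$ is Lipschitz. By the Borel--Cantelli lemma, $\hat\mu(\xi)\to0$ a.s.

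\subsection{Second Part}
The sheet is a.s.\ H\"older continuous on $F$, so the next lemma completes the proof. It rests on the classical use of Dirichlet's theorem. See Iosevich et al.\ (2026) for a related logarithmic obstruction.

\begin{lemma}\label{lem:holder}
Let $f:F\to\R^d$ be H\"older continuous of order $\alpha\in(0,1]$. If $f(F)$ carries a nonzero Rajchman measure $\mu$, then $F$ carries a log-diffuse measure.
\end{lemma}

\begin{proof}
Trigonometric polynomials are dense in $L^1(|\mu|)$, so $|\mu|$ is Rajchman as well. We may thus assume that $\mu=\theta\circ f^{-1}$ with $\theta\in\Pm(F)$. Suppose that $Q_k(\theta)\ge c>0$ for infinitely many $k$.

Fix a large integer $L$. For these $k$, put $n=\lfloor\alpha k/(3\log_2L)\rfloor$. Some $n$ cubes of $\D_k$, all meeting $F$, have a union of mass at least $cn/k$. Choose a point of $F$ in each, and let $y_1,\ldots,y_n$ be the first coordinates of their images. Dirichlet's theorem gives an integer $1\le u\le L^n$ with $\operatorname{dist}(uky_i,\Z)\le1/L$ for all $i$. Since $uk2^{-\alpha k}\to0$, for large $k$ we have
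\[
 \mu\left\{x:\operatorname{dist}(ukx_1,\Z)\le2/L\right\}\ge cn/k .
\]
Because $uk\to\infty$, Weyl's criterion shows that the left side tends to $4/L$. The right side tends to $c\alpha/(3\log_2L)$. This is impossible if $L$ is large.
\end{proof}

\section{Interpolation on Dissociate Sets}

We call a finite set $\Lambda\subset\Gamma_m$ \emph{dissociate} if no nonzero $\omega\in\{0,\pm1,\pm2\}^\Lambda$ satisfies both $\sum_z\omega_z=0$ and $\sum_z\omega_zz=0$. This variant of the usual notion is invariant under translations, and singletons are dissociate.

The following is a version of the lemma of Drury (1970), with the logarithmic bound of M\'ela (1982). We need the error to be nonnegative, so we include the proof.

\begin{lemma}\label{lem:interp}
Let $\Lambda\subset\Gamma_m$ be dissociate, $\beta,\e>0$, and $g:\Lambda\to[-\beta,\beta]$. There is $\psi\in\Sp_m$, with at most $3^{\#\Lambda}$ nonzero node values, such that
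\[
 \psi=g\text{ on }\Lambda,\qquad0\le\psi\le\e\text{ on }\Gamma_m\setminus\Lambda,\qquad
 \|\psi\|\le A\beta\left(1+\log_+(\beta/\e)\right).
\]
Here $A$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $\beta=1$ and $\e\le1$. Consider the vectors $\omega\in\{0,\pm1\}^\Lambda$ with $\sum\omega_z=1$. By dissociation, the corresponding points $x_\omega=\sum\omega_zz$ are distinct. For $v:\Lambda\to[-1,1]$, define $R_v\in\Sp_m$ by
\[
 R_v(x_\omega)=\prod_{z:\,\omega_z\neq0}\frac{v(z)}2,
\]
and let its other node values be zero. Then
\[
 \sum_{x\in\Gamma_m}R_v(x)e^{ix\cdot\xi}
 =\frac1{2\pi}\int_0^{2\pi}e^{-i\tau}\prod_{z\in\Lambda}\left(1+v(z)\cos(\tau+z\cdot\xi)\right)d\tau .
\]
The product is nonnegative, and by dissociation its mean over $(\tau,\xi)$ is one. Hence $\|R_v\|\le1$.

Choose an integer $1\le D\le A(1+\log(1/\e))$ such that $\e'=8D2^{-D}\le\e$. Bernstein's inequality states that $|P'(0)|\le4D\sup_{[-1/4,1/4]}|P|$ for polynomials $P$ of degree at most $D$. By the Hahn--Banach theorem, there is a real measure $\sigma$ on $[-1/4,1/4]$, of total variation at most $8D$, such that $\int P\,d\sigma=2P'(0)$ for these polynomials. Put
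\[
 v=g-\e'/2,\qquad\psi=\int R_{sv}\,\sigma(ds)+\e'R_1 .
\]
Then $\psi=g$ on $\Lambda$, and $\|\psi\|\le8D+1$.

Suppose $\omega$ has $l\ge2$ nonzero entries. If $l\le D$, the integral vanishes at $x_\omega$. If $l>D$, its modulus there is at most $8D4^{-l}\le\e'2^{-l}$, because $|sv|\le1/2$. Since $R_1(x_\omega)=2^{-l}$, we obtain $0\le\psi(x_\omega)\le\e$.
\end{proof}

\section{A Criterion for Uniqueness}

\begin{proposition}\label{pr:U}
Let $E\subset\R^d$ be compact, and $T<\infty$. Suppose that for every $m_0$ there is a finite family of triples $(\lambda_j,m_j,\Lambda_j)$ with these properties:
\begin{enumerate}
\item $\lambda_j>0$, $\sum_j\lambda_j\le T$, and $m_j\ge m_0$;
\item $\Lambda_j\subset\Gamma_{m_j}$ is dissociate, and $\#\Lambda_j\le m_j/2$;
\item for every $x$ in some neighborhood of $E$, and every choice of points $z^m\in\Gamma_m$ with $|z^m-x|_\infty<2^{-m}$, we have $\sum_j\lambda_j\1_{\Lambda_j}(z^{m_j})\ge1$.
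\end{enumerate}
Then $E$ is a set of uniqueness.
\end{proposition}

We shall start from a positive constant, and make small corrections on $\Lambda_1,\Lambda_2,\ldots$ until the function vanishes near $E$. The difficulty is that each correction leaks outside $\Lambda_j$, and spoils the zeros obtained earlier. A distribution can detect this leak, however small it is in the supremum norm.

We therefore multiply each correction by an auxiliary function that vanishes wherever the work is finished. The auxiliary functions are built by the same procedure. They are arranged in ranks, and each rank is used to suppress the lower ones. The corrections to a function of high rank are concentrated just before its use, which keeps its norm small.

\subsection{Paths}
Fix one family. Let $\lambda=2^{-K-3}$, where $K\ge1$ is large. Replace the $j$th triple by $\lceil\lambda_j/\lambda\rceil$ copies of weight $\lambda$. After increasing $T$ by one, we may assume that there are $J$ triples, all of weight $\lambda$, that $J\lambda\le T$, and that $m_1\le\cdots\le m_J$. No constant below depends on $K$ or on the family.

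Consider the Markov chain that runs backward in $j$, and moves from $z_{j+1}\in\Gamma_{m_{j+1}}$ to $z_j\in\Gamma_{m_j}$ with probability $\varphi_{m_j,z_j}(z_{j+1})$. We may also start it at any point $z_{J+1}=x\in\R^d$. Step $j$ of a path is a \emph{hit} if $z_j\in\Lambda_j$, and a \emph{miss} otherwise.

By \eqref{eq:refine}, the law of $z_j$ given $z_{J+1}=x$ is $z\mapsto\varphi_{m_j,z}(x)$. In particular $|z_j-x|_\infty<2^{-m_j}$. Also $z_j=z_{j+1}$ when $m_j=m_{j+1}$. Hence condition (3) gives
\begin{equation}\label{eq:hits}
 \text{every path that starts at a point near $E$ has at least $1/\lambda$ hits.}
\end{equation}

\subsection{Barriers}
Let $R\ge1$ be a constant, to be chosen later in terms of $T$. For $\nu\ge0$, define
\[
 \Delta_\nu=2^{-\nu-3},\qquad r_\nu=R\,8^\nu,\qquad\eta_\nu=e^{-2Tr_{\nu+1}} .
\]
Put $a_0=0$, and let $a_\nu<b_\nu<c_\nu<a_{\nu+1}$ be spaced $\Delta_\nu$ apart. All these points lie in $[0,3/4)$, and $b_K=a_K+\lambda$. We define the following functions on $[0,3/4)$.
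\begin{itemize}
\item $\rho$ increases linearly from $r_\nu$ to $r_{\nu+1}$ on $[a_\nu,b_\nu]$, and equals $r_{\nu+1}$ on $[b_\nu,a_{\nu+1}]$. We write $\rho_i=\max(\rho,r_i)$.
\item $\eta$ equals $\eta_\nu$ on $[a_\nu,c_\nu]$, and decreases linearly to $\eta_{\nu+1}$ on $[c_\nu,a_{\nu+1}]$.
\item $\alpha_0=\1_{[0,c_0)}$. For $i\ge1$, $\alpha_i$ increases linearly from $0$ to $1$ on $[b_{i-1},c_{i-1}]$, equals $1$ on $[c_{i-1},c_i)$, and is zero elsewhere.
\item $\gamma_i$ equals $1$ on $[0,c_i]$, decreases linearly to $0$ on $[c_i,a_{i+1}]$, and is zero afterward.
\end{itemize}
A \emph{score} is a multiple of $\lambda$ in $[0,b_K]$, and a \emph{rank} is an integer in $[0,K]$. Let $t,u\in[0,T]$ and $H\in(0,1]$. For a rank $i$ and a score $s<b_K$, define
\begin{equation}\label{eq:barriers}
\begin{split}
 L_i(s,u)&=H\alpha_i(s)e^{-\rho(s)u},\\
 U_i(s,u)&=e^t\left(H\gamma_i(s)e^{-\rho_i(s)u}+\eta(s)\1_{\{s\ge c_i\}}\right).
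\end{split}
\end{equation}
We suppress $t$ and $H$ in the notation. For the final score, put $L_i(b_K,u)=U_i(b_K,u)=0$. Wherever $\alpha_i>0$ we have $\gamma_i=1$ and $\rho_i=\rho$. Thus $0\le L_i\le U_i$.

For ranks $i$ and $n$ with $n\ge i-1$, let $\ell=\max(i,n)$, and define
\begin{equation}\label{eq:beta}
 \beta_{i,n}(u)=\frac{8e^T}{\Delta_\ell}e^{-r_\ell u/2},\qquad
 \e_{i,n}(u)=\begin{cases}\frac1{16}e^{-r_{i+1}u},&n\le i,\\[2pt]2^{-n-4}\eta_{n+1},&n>i.\end{cases}
\end{equation}
Sums over $n$ will always run over the ranks $n\ge i-1$.

\begin{lemma}\label{lem:barrier}
Let $s<b_K$ be a score in $[a_\nu,a_{\nu+1})$, and suppose $e^{-Tr_{\nu+1}}\le H\le1$. Let $L_n(s,0)\le Y_n\le U_n(s,0)$ for every rank $n$. Then, for every rank $i$ and every $u\in[0,T]$:
\begin{enumerate}
\item[(i)] $\sum_n\e_{i,n}(u)Y_n\le U_i(s,u)$.
\item[(ii)] For some rank $n\ge i-1$, every point of $[L_i(s,u),U_i(s,u)]$ is within distance $\lambda\beta_{i,n}(u)Y_n$ of the interval $[L_i(s+\lambda,u),U_i(s+\lambda,u)]$.
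\end{enumerate}
\end{lemma}

\begin{proof}
The assumption on $H$ implies that
\begin{equation}\label{eq:eta}
 \eta_{\nu+1}\le\eta(s)\le\eta_\nu\le He^{-r_{\nu+1}u}.
\end{equation}
In particular, $Y_n\le2e^tH$ for all $n$.

(i) Suppose first that $s<c_i$. Then $U_i(s,u)\ge e^tHe^{-r_{i+1}u}$, whereas $\sum_n\e_{i,n}(u)\le\frac3{16}e^{-r_{i+1}u}$. This suffices.

Next suppose that $s\ge c_i$. For $n\le i$ we have $Y_n\le e^t(H\gamma_i(s)+\eta(s))$. Also $\rho_i(s)=r_{i+1}$ if $\gamma_i(s)>0$. So each of the at most two terms with $n\le i$ is at most $U_i(s,u)/16$. Now let $n>i$. If $n<\nu$, then $\gamma_n(s)=0$, so $Y_n\le e^t\eta(s)$. If $n\ge\nu$, then $\eta_{n+1}\le\eta(s)$ and $Y_n\le2e^t$. In both cases $\e_{i,n}(u)Y_n\le2^{-n-3}e^t\eta(s)$. These terms add up to at most $U_i(s,u)/8$.

(ii) We must bound the increase of $L_i$ and the decrease of $U_i$ when $s$ is replaced by $s+\lambda$. In each of the following cases we name a rank $n$ with $\alpha_n(s)=1$, so that $Y_n\ge H$. For the ranks $i$ that are not mentioned, the interval does not shrink.

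\emph{Case 1: $\nu<K$ and $s\in[a_\nu,b_\nu)$.} No $L_i$ increases, and only $U_\nu$ can decrease. It decreases by at most
\[
 e^TH\,\frac{\lambda r_{\nu+1}}{\Delta_\nu}\,ue^{-r_\nu u}\le\lambda\beta_{\nu,\nu}(u)H,
\]
because $ye^{-y/2}\le1$ for $y\ge0$. Take $n=\nu$.

\emph{Case 2: $\nu<K$ and $s\in[b_\nu,c_\nu)$.} No $U_i$ decreases, and only $L_{\nu+1}$ increases. It increases by $\lambda\Delta_\nu^{-1}He^{-r_{\nu+1}u}\le\lambda\beta_{\nu+1,\nu}(u)H$. Take $n=\nu$.

\emph{Case 3: $\nu<K$ and $s\in[c_\nu,a_{\nu+1})$.} No $L_i$ increases, and $U_i$ decreases only for $i\le\nu$. By \eqref{eq:eta}, it decreases by at most
\[
 e^T\lambda\Delta_\nu^{-1}\left(He^{-r_{\nu+1}u}+\eta_\nu\right)\le\lambda\beta_{i,\nu+1}(u)H .
\]
Take $n=\nu+1$.

\emph{Case 4: $s=a_K$.} The new interval is $\{0\}$ for every $i$. Since $\lambda=\Delta_K$, \eqref{eq:eta} gives $U_i(s,u)\le e^THe^{-r_Ku}\le\lambda\beta_{i,K}(u)H$. Take $n=K$.
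\end{proof}

\subsection{The Construction}
Along a path, put $s_1=0$ and $H_1=1$. Let $s_{j+1}=\min(s_j+\lambda,b_K)$ if step $j$ is a hit, and $s_{j+1}=s_j$ otherwise. Put $H_{j+1}=H_je^{-\lambda\rho(s_{j+1})}$. Thus $s_j$ and $H_j$ depend only on $z_1,\ldots,z_{j-1}$. Since $\rho$ is nondecreasing, $H_j$ satisfies the assumption of Lemma~\ref{lem:barrier} whenever $s_j<b_K$.

For each rank $i$ and each $1\le h\le J+1$ we construct a spline $f_{i,h}$, together with a function $v_{i,h}$ of the path. Both are modified at the steps $j<h$, and are used at step $h$. Initially they are the constants
\[
 f_{0,h}=v_{0,h}=e^{-R(h-1)\lambda},\qquad f_{i,h}=v_{i,h}=0\quad(i\ge1).
\]
We maintain the following properties just before step $j$, for all $i$ and all $h\ge j$:
\begin{enumerate}
\item[(a)] $v_{i,h}$ depends only on $z_1,\ldots,z_{j-1}$, $f_{i,h}\in\Sp_{m_j}$, and
\[
 f_{i,h}(z)=\E[v_{i,h}\mid z_j=z]\qquad(z\in\Gamma_{m_j}).
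\]
\item[(b)] On every path, $L_i(s_j,u)\le v_{i,h}\le U_i(s_j,u)$, where $u=(h-j)\lambda$, $t=(j-1)\lambda$, and $H=H_j$.
\end{enumerate}
Both hold when $j=1$.

We now describe step $j$. Write $Y_n=v_{n,j}$. By (b), these numbers are nonnegative and satisfy the assumption of Lemma~\ref{lem:barrier}. They all vanish if $s_j=b_K$. Fix $i$ and $h>j$, and let $u$, $t$, $H$ be as in (b).

On a path with a hit at step $j$, move $v_{i,h}$ to the nearest point of the interval $[L_i(s_{j+1},u),U_i(s_{j+1},u)]$. If $s_j=b_K$ there is no change. In every case, Lemma~\ref{lem:barrier}(ii) lets us write the change as $\sum_ng_nY_n$, where the $g_n$ depend on the path and $|g_n|\le\lambda\beta_{i,n}(u)$. For $z\in\Lambda_j$, put
\[
 \bar g_n(z)=\frac{\E[g_nY_n\mid z_j=z]}{\E[Y_n\mid z_j=z]},
\]
with $0/0=0$. Since $Y_n\ge0$, we have $|\bar g_n|\le\lambda\beta_{i,n}(u)$. Lemma~\ref{lem:interp} provides $\psi_n\in\Sp_{m_j}$ that equals $\bar g_n$ on $\Lambda_j$, and has its other node values in $[0,\lambda\e_{i,n}(u)]$.

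On a path with a miss at step $j$, add $\sum_n\psi_n(z_j)Y_n$ to $v_{i,h}$. Finally, make the replacement
\begin{equation}\label{eq:update}
 f_{i,h}\ \longleftarrow\ f_{i,h}+\sum_n\psi_n\odot f_{n,j},
\end{equation}
where the products are taken in $\Sp_{m_j}$.

The identity $f_{i,h}(z)=\E[v_{i,h}\mid z_j=z]$ is preserved, both on and off $\Lambda_j$. Evaluating a spline at the nodes of $\Gamma_{m_{j+1}}$ amounts to averaging over one move of the chain. So (a) holds for $j+1$.

After a hit, and by Lemma~\ref{lem:barrier}(i) also after a miss, we have
\[
 L_i(s_{j+1},u)\le v_{i,h}\le(1+\lambda)U_i(s_{j+1},u).
\]
Now keep the score $s_{j+1}$ fixed, and replace $(u,t,H_j)$ by $(u-\lambda,t+\lambda,H_{j+1})$. This leaves $L_i$ unchanged. Since $\rho_i\ge\rho$, it multiplies $U_i$ by at least $e^\lambda$. So (b) holds for $j+1$.

After the last step, put $f=f_{0,J+1}$. Then $f(x)=\E[v_{0,J+1}\mid z_{J+1}=x]$ for every $x\in\R^d$. By \eqref{eq:hits}, every path that starts near $E$ has final score $b_K$. On such a path $v_{0,J+1}=0$, by (b). Therefore
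\begin{equation}\label{eq:zero}
 f=0\text{ on a neighborhood of }E.
\end{equation}

\subsection{The Norms}
We call the splines $\psi_n\odot f_{n,j}$ in \eqref{eq:update} \emph{corrections}. Let $A$ be the constant of Lemma~\ref{lem:interp}, and define
\[
 \kappa_{i,n}=A\sum_{u\in\lambda\Z\cap(0,T]}\lambda\beta_{i,n}(u)\left(1+\log_+\frac{\beta_{i,n}(u)}{\e_{i,n}(u)}\right).
\]
For $n\le i$, the factor in parentheses is at most a constant times $1+i+r_iu$. For $n>i$, it is at most a constant times $r_n$. These constants depend only on $T$, and not on $R$. Also $\sum_{u\in\lambda\Z,\,u>0}\lambda e^{-ru}\le1/r$ for all $r>0$. Hence there is $A_T\ge1$, depending only on $T$, such that
\begin{equation}\label{eq:kappa}
 \kappa_{i,n}\le A_T\frac{(i+1)2^i}{r_i}\quad(n\le i),\qquad\kappa_{i,n}\le A_T2^n\quad(n>i).
\end{equation}
Now choose
\[
 \delta=\frac1{8A_T},\qquad R=64A_T^2,\qquad M_0=2,\qquad M_i=\delta2^{-i}M_{i-1}.
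\]
Then
\begin{align*}
 \sum_{n>i}\kappa_{i,n}M_n&\le A_T\delta\sum_{n>i}M_{n-1}\le\frac{M_i}4,\\
 \sum_{n\le i}\kappa_{i,n}M_n&\le\frac{2A_T(i+1)}{2^iR\delta}M_i\le\frac{M_i}4 .
\end{align*}
We claim that the final version of $f_{i,h}$ has norm at most $M_i$, and argue by induction on $h$. By \eqref{eq:alg}, Lemma~\ref{lem:interp}, and the induction hypothesis, the norms of all the corrections to $f_{i,h}$ add up to at most $\sum_n\kappa_{i,n}M_n\le M_i/2$. The initial constant is also at most $M_i/2$. This proves the claim. In particular,
\begin{equation}\label{eq:f}
 f=e^{-RJ\lambda}+\sum_\chi\chi,\qquad\sum_\chi\|\chi\|\le1,
\end{equation}
where $\chi$ runs over the corrections to $f_{0,J+1}$.

\subsection{Proof of Proposition \ref{pr:U}}
Let $S$ be supported in $E$ and satisfy \eqref{eq:pf}. Each $\chi$ in \eqref{eq:f} belongs to some $\Sp_m$ with $m\ge m_0$, and has at most $3^{m/2}$ nonzero node values. Hence
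\[
 |\hat\chi|\le3^{m/2}2^{-md}\|\chi\|\le(\sqrt3/2)^{m_0}\|\chi\| .
\]
Combine this with \eqref{eq:pair}, \eqref{eq:zero}, and \eqref{eq:f}. For every $\Xi>0$, we obtain
\[
 e^{-RT}|\hat S(0)|\le\sup_{|\xi|>\Xi}|\hat S(\xi)|+A\,\Xi^d(\sqrt3/2)^{m_0}\sup|\hat S| .
\]
Recall that $R$ depends only on $T$. Let $m_0\to\infty$, and then $\Xi\to\infty$, to see that $\hat S(0)=0$. The same applies to $e^{-i\zeta\cdot x}S$ for every $\zeta\in\R^d$. Thus $S=0$.\qed

\section{Proof of Theorem \ref{th:U}}

The first assertion is contained in Theorem~\ref{th:R}. In this section $N=1$, and $F$ carries no log-diffuse measure.

\subsection{First Reduction}
Call a closed set $Z\subset\T$ \emph{thin} if there is $T_0<\infty$ with the following property. For every $k_0$ there are finitely many weights $w_j>0$ and sets $D_j$ such that
\begin{equation}\label{eq:thin}
 \sum_jw_j\le T_0,\qquad\sum_jw_j\1_{D_j}\ge1\text{ on }Z,
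\end{equation}
where $D_j$ is a union of at most $k_j$ cylinders of some level $k_j\ge k_0$. The next lemma is modeled on the basis theorem for sets of extended uniqueness (Kechris and Louveau, 1987).

\begin{lemma}\label{lem:thin}
$\T$ is a countable union of thin sets.
\end{lemma}

\begin{proof}
Remove from $\T$ every cylinder that can be covered by countably many thin sets. Suppose that the remaining closed set $Z$ is not empty. Then no nonempty set $Z\cap[I]$ is thin. For $\theta\in\Pm(\T)$, let $Q_k^*(\theta)$ be the largest mass of a union of at most $k$ cylinders of level $k$. This is convex in $\theta$, and $Q_k(\theta\circ\pi^{-1})\le3Q_k^*(\theta)$. We shall find $\theta$ with $Q_k^*(\theta)\to0$, which is a contradiction.

Let $Z'=Z\cap[I]$ be nonempty, and $\e>0$. For some $k_0$, \eqref{eq:thin} cannot be achieved on $Z'$ with $T_0=1/\e$. We claim that some $\sigma\in\Pm(Z')$ has $Q_k^*(\sigma)\le\e$ for all $k\ge k_0$. If not, compactness gives finitely many admissible sets $D_j$ with $\max_j\sigma(D_j)>\e$ for all $\sigma\in\Pm(Z')$. By the minimax theorem, a convex combination of the $\1_{D_j}$ is then at least $\e$ on $Z'$. This contradicts the choice of $k_0$.

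Take convex combinations of such measures. We find that for all $\theta\in\Pm(Z)$, $l\ge0$, and $\e>0$, some $\sigma\in\Pm(Z)$ agrees with $\theta$ on the cylinders of level at most $l$, and has $Q_k^*(\sigma)\le\e$ for all large $k$.

Start with any $\theta_0\in\Pm(Z)$ and $\ell_0=0$. Suppose that $Q_k^*(\theta_n)\le2^{-n}$ for $k\ge\ell_n$. Put $M=2^n$ and $l_0=\ell_n$. For $i=1,\ldots,M$, choose $\sigma_i\in\Pm(Z)$ and then $l_i>l_{i-1}$, so that $\sigma_i$ agrees with $\theta_n$ up to level $l_{i-1}$, and $Q_k^*(\sigma_i)\le2^{-n-1}$ for $k\ge l_i$. Let $\theta_{n+1}$ be the average of the $\sigma_i$, and $\ell_{n+1}=l_M$.

Then $\theta_{n+1}$ agrees with $\theta_n$ up to level $\ell_n$, and $Q_k^*(\theta_{n+1})\le2^{-n-1}$ for $k\ge\ell_{n+1}$. For each $k\ge\ell_n$, at most one index $i$ has $Q_k^*(\sigma_i)>2^{-n}$. So $Q_k^*(\theta_{n+1})\le2^{1-n}$ for these $k$. The weak limit $\theta$ of the $\theta_n$ therefore has $Q_k^*(\theta)\le2^{1-n}$ for $\ell_n\le k\le\ell_{n+1}$.
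\end{proof}

Suppose that $S\neq0$ satisfies \eqref{eq:pf}, and is supported in a countable union of compact sets. By Baire's theorem, there is a smooth cutoff $\zeta$ such that $\zeta S$ is nonzero and is supported in one of them. Moreover, $\zeta S$ satisfies \eqref{eq:pf}. It therefore suffices to prove that $B(\pi Z)$ is a.s.\ a set of uniqueness for each fixed thin set $Z$.

\subsection{Second Reduction}
The intervals that make up $D_j$ may be clustered at many scales. We replace them by well-spaced points. A \emph{gap} of a finite subset of $\R$ is an interval between two consecutive points.

\begin{lemma}\label{lem:gaps}
Let $k$ be large, $w=\lceil\sqrt k\rceil$, and let $P\subset\R_+$ have at most $k/100$ points. There are a set $G$ of integers in $(k/2,k]$, and sets $P_i\subset P$ for $i\in G$, such that:
\begin{enumerate}
\item every gap of $P_i$ is longer than $2^{w-i}$;
\item for every integer $l\ge1$, at most $l/10$ gaps of $P_i$ have length at most $2^{l-i}$;
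\item every $p\in P$ is within distance $k2^{-i}/100$ of $P_i$ for at least $k/4$ values $i\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a gap of $P$ has order $e\in\Z$ if its length lies in $(2^{-e},2^{1-e}]$. Call $i\in(k/2,k]$ bad if, for some $l\ge1$, more than $l/10$ gaps have order in $(i-l,i]$. Select such intervals $(i-l,i]$ greedily, from right to left. We obtain disjoint intervals that cover the bad integers, and their total length is at most $10\,\#P\le k/10$. Let $G$ consist of the remaining integers in $(k/2,k]$.

An $i$-cluster is a maximal run of points of $P$ whose gaps have length at most $2^{-i}$. In each $(i-w)$-cluster, select an $i$-cluster with the largest number of points. Let $P_i$ contain one point of each selected cluster. Every gap of $P_i$ contains its own gap of $P$ of length greater than $2^{w-i}$. This proves (1), and also (2) when $i\in G$.

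If the $i$-cluster of $p$ is not selected, then it has at most half as many points as the $(i-w)$-cluster of $p$. In each residue class modulo $w$, this happens for at most $\log_2k$ values of $i$. Hence the cluster of $p$ is selected for at least $k/2-k/10-w\log_2k\ge k/4$ values $i\in G$. An $i$-cluster has diameter at most $k2^{-i}/100$, and (3) follows.
\end{proof}

For $i\in G$, define the integer $m=m(i,k)$ by
\begin{equation}\label{eq:m}
 k^22^{-i/2}\le2^{-m}<2k^22^{-i/2}.
\end{equation}
Then $m\ge k/5$ when $k$ is large. For $p\in P_i$, let $z_p$ be a point of $\Gamma_m$ nearest to $B(p)$. Put $\Lambda(P_i)=\{z_p:p\in P_i\}$.

\begin{lemma}\label{lem:diss}
If $k$ is large, then $\Lambda(P_i)$ is dissociate with probability at least $1-1/k$.
\end{lemma}

\begin{proof}
Suppose it is not dissociate. Then some nonzero $\omega\in\{0,\pm1,\pm2\}^{P_i}$ with $\sum\omega_p=0$ satisfies
\begin{equation}\label{eq:rel}
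 \Big|\sum_p\omega_pB_1(p)\Big|\le k2^{-m}\le2k^32^{-i/2},
\end{equation}
where $B_1$ is the first coordinate of $B$. For a gap $I$ of $P_i$, let $\Omega_I\in\Z$ be the sum of the $\omega_p$ to the left of $I$. The sum in \eqref{eq:rel} is Gaussian, with variance
\[
 V(\omega)=\sum_I\Omega_I^2|I|>2^{w-i}.
\]
If $V(\omega)\le2^{l-i}$, then $\Omega_I=0$ on every gap longer than $2^{l-i}$. On any other gap, $\Omega_I$ has at most five possible values, given its value on the preceding gap. The $\Omega_I$ determine $\omega$. So at most $5^{l/10}\le2^{l/4}$ vectors $\omega$ have $V(\omega)\le2^{l-i}$.

If $V(\omega)>2^{l-1-i}$, then \eqref{eq:rel} has probability at most $Ak^32^{-l/2}$. Summing over $l>w$, we find that the probability of failure is at most $Ak^32^{-\sqrt k/4}$.
\end{proof}

\subsection{Conclusion of the Proof}
Let $Z$ be thin, let $k_0$ be large, and take a family $(w_j,D_j,k_j)$ as in \eqref{eq:thin}. We build triples for Proposition~\ref{pr:U}.

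Fix $j$, and write $k=k_j$. The dyadic intervals that define $D_j$ have at most $k$ left endpoints. Split these into at most $200$ sets $P$, each with at most $k/100$ points. Apply Lemma~\ref{lem:gaps} to each $P$. For each $i\in G$, and each $a\in\{-2,\ldots,2\}^d$, form the triple
\[
 \left(4w_j/k,\ m,\ \Lambda(P_i)+2^{-m}a\right),\qquad m=m(i,k).
\]
If $\Lambda(P_i)$ is not dissociate, split this triple into at most $k$ triples, one for each point, all with the same weight $4w_j/k$.

Condition (2) of Proposition~\ref{pr:U} holds, and all the levels $m$ are at least $k_0/5$. By Lemma~\ref{lem:diss}, the total weight $T(k_0)$ satisfies
\[
 \E\,T(k_0)\le1600\cdot5^d\,T_0 .
\]
Fatou's lemma gives $\liminf_{k_0\to\infty}T(k_0)<\infty$ a.s. This is condition (1), with a random $T$.

It remains to check condition (3). Let $t=\pi(\tau)$, where $\tau\in Z\cap D_j$. Then $t$ is within $2^{-k}$ of a point of one of the sets $P$. So for at least $k/4$ values of $i$, some $p\in P_i$ has $|t-p|\le k2^{-i}$. By L\'evy's modulus of continuity and \eqref{eq:m}, the following holds a.s.\ for all large $k_0$, uniformly in these choices:
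\[
 |B(t)-B(p)|_\infty\le Ak2^{-i/2}<2^{-m}.
\]
Hence $|x-z_p|_\infty<\frac32\,2^{-m}$ for all $x$ near $B(t)$. Every $z\in\Gamma_m$ with $|z-x|_\infty<2^{-m}$ then lies in one of the sets $\Lambda(P_i)+2^{-m}a$. The triples built from $D_j$ thus contribute at least $w_j$ to the sum in condition (3). By \eqref{eq:thin}, that sum is at least one.

Proposition~\ref{pr:U} now shows that $B(\pi Z)$ is a.s.\ a set of uniqueness.\qed

\section{Proof of Theorem \ref{th:Lq}}

\subsection{First Part}
Choose $a>0$ with $F\subset[a,\infty)^N$. We use the decomposition that underlies the sectorial local nondeterminism of Khoshnevisan and Xiao (2007, Section 4). On $[a,\infty)^N$, the first coordinate of the sheet can be written as
\[
 B_1(t)=a^{(N-1)/2}\sum_{l=1}^NX_l(t_l-a)+Y(t),
\]
where the $X_l$ are standard Brownian motions, and $X_1,\ldots,X_N,Y$ are independent centered Gaussian processes.

Fix an integer $n$ with $2n\ge q$. Let $\omega_1,\ldots,\omega_{2n}$ be $n$ plus signs and $n$ minus signs. Given $t^1,\ldots,t^{2n}\in F$, order these points by their $l$th coordinates. Let $\Pi_l$ pair the first with the second, the third with the fourth, and so on. Between two paired points the partial sum of the signs is odd. Hence
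\[
 \operatorname{Var}\Big(\sum_j\omega_jB_1(t^j)\Big)\ge a^{N-1}\sum_{l=1}^N\sum_{\{i,j\}\in\Pi_l}|t^i_l-t^j_l| .
\]
Put $\mu=\theta\circ B^{-1}$ and $\kappa=a^{N-1}|\xi|^2/2$. Summing over all possible pairings, we obtain
\begin{equation}\label{eq:mom}
 \E|\hat\mu(\xi)|^{2n}\le\sum_{\Pi_1,\ldots,\Pi_N}\int_{F^{2n}}\prod_{l}\prod_{\{i,j\}\in\Pi_l}e^{-\kappa|t^i_l-t^j_l|}\,d\theta^{2n}.
\end{equation}
Write $e^{-\kappa|u-v|}=\int\phi(u-y)\phi(v-y)\,dy$, where $\phi(u)=\sqrt{2\kappa}\,e^{-\kappa u}\1_{\{u>0\}}$. Each integral in \eqref{eq:mom} becomes the integral of a product of $2n$ copies of $g(y)=\int\prod_l\phi(t_l-y_l)\,\theta(dt)$. Every real variable occurs in exactly two of the factors. By the generalized Cauchy--Schwarz inequality (Finner, 1992), such an integral is at most $\|g\|_2^{2n}$. Since $\|g\|_2^2\le\iint e^{-\kappa|s-t|}\,\theta(ds)\,\theta(dt)$, it follows that
\[
 \E|\hat\mu(\xi)|^q\le A\left(\iint e^{-\kappa|s-t|}\,\theta(ds)\,\theta(dt)\right)^{q/2}.
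\]
Integration over $\xi$ gives $\E\|\hat\mu\|_q^q\le AJ_q(\theta)$.

\subsection{Second Part}
Suppose that $J_q\equiv\infty$ on $\Pm(F)$, and let $p=q/(q-1)$. For $\theta\in\Pm(\T)$, put $s_m(\theta)=\sum_{I\in\D_{2m}}\theta([I])^2$. When $\kappa\ge4^m$, Schur's test bounds the double integral in \eqref{eq:J}, for the measure $\theta\circ\pi^{-1}$, by $As_m(\theta)$. Therefore
\[
 \sum_{m\ge0}2^{md}s_m(\theta)^{q/2}=\infty\qquad\text{for all }\theta\in\Pm(\T).
\]
The partial sums are continuous in $\theta$, so they diverge uniformly by compactness.

Fix $\delta>0$. By duality and the minimax theorem, there are an integer $M$ and numbers $c_I\ge0$, for $I\in\D_{2m}$ and $m\le M$, such that
\[
 \sum_{m\le M}c_{I_{2m}}\ge1\quad\text{for all }(I_k)\in\T,\qquad
 \sum_{m\le M}2^{-mdp/q}\Big(\sum_{I\in\D_{2m}}c_I^2\Big)^{p/2}\le\delta .
\]
Only cubes that meet $F$ are used here. For $z\in\Gamma_m$, let $c_m(z)$ be the largest $c_I$ among the $I\in\D_{2m}$ for which $B(I)$ is within distance $2^{1-m}$ of $z$ in the maximum norm. Put $c_m(z)=0$ if there is no such cube. Define
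\[
 \sigma_m=2^{-md/q}\Big(\sum_zc_m(z)^2\Big)^{1/2}.
\]
Kolmogorov's continuity estimate gives $\E(1+2^m\operatorname{diam}B(I))^d\le A$ for these cubes. Hence $\E\sum_zc_m(z)^2\le A\sum_{I\in\D_{2m}}c_I^2$. Since $p<2$, Jensen's inequality yields
\begin{equation}\label{eq:sig}
 \E\sum_m\sigma_m^p\le A\delta .
\end{equation}

Put $g_{-1}=1$. Let $g_m\in\Sp_m$ have the node values $(g_{m-1}(z)-c_m(z))_+$. Suppose that $t=\pi((I_k))$ and $|x-B(t)|_\infty<2^{-M}$. Using \eqref{eq:refine}, induction on $m\le M$ shows that
\[
 \varphi_{m,z}(x)>0\quad\Longrightarrow\quad g_m(z)\le\Big(1-\sum_{i\le m}c_{I_{2i}}\Big)_+ .
\]
Thus $g_M$ vanishes near $B(F)$. We have $1-g_M=\sum_m\chi_m$, where the spline $\chi_m=g_{m-1}-g_m\in\Sp_m$ has node values in $[0,c_m(z)]$.

We can write $\hat\chi_m(\xi)=2^{-md}(\hat\varphi P_m)(2^{-m}\xi)$, where $P_m$ is the $2\pi$-periodic trigonometric polynomial whose coefficients are these node values. For $i\in\Z$, let $\Omega_i=\{2^{i-1}<|\xi|\le2^i\}$. There is $b>0$ such that
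\[
 \|\hat\chi_m\|_{L^p(\Omega_i)}=2^{-md/q}\|\hat\varphi P_m\|_{L^p(\Omega_{i-m})}\le A2^{-b|i-m|}\sigma_m .
\]
For $i\le m$ this follows from H\"older's inequality and $p<2$. For $i>m$, sum over the periods of $P_m$, and use $\hat\varphi(\xi)\le A\prod_l(1+\xi_l^2)^{-1}$. Young's inequality for sequences now gives
\[
 \|(1-g_M)^\wedge\|_p^p\le A\sum_m\sigma_m^p .
\]
Take $\delta=2^{-n}$ for $n=1,2,\ldots$. By \eqref{eq:sig}, the corresponding norms tend to zero a.s.

On this event, let $S$ be supported in $B(F)$, with $\hat S\in L^q$. Then \eqref{eq:pair} and H\"older's inequality give $\hat S(0)=0$. The same holds for every $e^{-i\zeta\cdot x}S$, so $S=0$.\qed

\section{Final Remarks}\label{sec:final}

We close by showing that Theorem~\ref{th:U} goes beyond both classical conditions.

First, let $h$ be any Hausdorff gauge with $h(0+)=0$. Some dense $G_\delta$ subset of $[1,2]$ has zero $h$-measure. By a theorem of Debs and Saint Raymond (1987), every nonmeager Borel set has a compact subset $F$ that carries a Rajchman probability measure. Apply Lemma~\ref{lem:holder} to the identity map to see that $F$ carries a log-diffuse measure. Thus $F$ has zero $h$-measure, and yet $B(F)$ is a.s.\ a set of multiplicity.

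Second, let $k_1=1$ and $k_{j+1}=2^{k_j}$. Say that $j$ is null for a binary sequence $(e_l)$ if $e_l=0$ whenever $k_j<l\le k_{j+1}$. Let $F$ consist of the sums $\sum e_l2^{-l}$ for which at least half of the indices $j$ in each block $[2^n,2^{n+1})$, $n\ge1$, are null. The points for which $j$ is null lie in $k_{j+1}$ intervals of $\D_{k_{j+1}}$. Averaging over a block shows that $\limsup_kQ_k(\theta)\ge1/2$ for every $\theta\in\Pm(F)$. So $B(F)$ is a.s.\ a set of uniqueness.

On the other hand, in any nonempty relatively open part of this set, the digits in $(k_{j-1},k_{j+1}]$ can be prescribed freely once $j$ is large. Every such part therefore has lower box dimension one. By Baire's theorem, $F$ is not even a countable union of sets that satisfy Salem's condition.

We do not know whether the uniqueness assertion of Theorem~\ref{th:U} holds for the Brownian sheet when $N\ge2$. Lemmas~\ref{lem:gaps} and~\ref{lem:diss} are the only steps that depend on having a single time parameter.

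\end{document}
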